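\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{ex}{Example}[section]
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Nb}{N_{[\,]}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{\sc On the entropy of multivariate distribution functions: A trimming based approach.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The bracketing entropy of the class of distribution functions on $[0,1]^d$, $d\geq2$, has been known only up to a power of $\log(1/\eps)$. We show that its exact order is $\eps^{-1}\log^d(1/\eps)$ in every $L_p$ norm, $1\leq p<\infty$, and that the class of copulas has metric entropy of the same order in the Kolmogorov distance. Both facts follow from a sharp estimate for the entropy of the set of trimmings of a probability, valid up to trimming levels so high that every copula is close to a trimming of the uniform law. The upper bound uses that a sample from a trimmed law is not too unlikely under the original one. The lower bound comes from random trimmings of the uniform law. As an application we determine, in every dimension, the number of bits needed for approximate orthogonal range counting, which was known only up to dimension two.
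\end{abstract}

\section{Introduction}

The performance of a nonparametric procedure depends to a large extent on the size of the class of functions in which it searches. For distribution functions (d.f.'s) on the line this size is well understood: $e^{C/\eps}$ brackets of width $\eps$ suffice to cover them (Theorem 2.7.5 in \citealp{vdVW}). For the class $\mathcal F_d$ of d.f.'s of probabilities on $[0,1]^d$, $d\geq 2$, a logarithmic factor appears, and its exponent has not been identified. This factor enters the rates obtained for maximum likelihood with multivariate censored data \citep{GaoWellner} and for risk minimization over functions of bounded variation \citep{Bibaut}.

Let us fix some terms. We identify a probability $Q$ with its d.f. $F_Q$, and write $d_K(F,G)=\sup_z|F(z)-G(z)|$ for the Kolmogorov distance. For a class $\mathcal H$ of functions, $N(\eps,\mathcal H)$ is the least number of closed $d_K$-balls of radius $\eps$ that cover it. A bracket is a set $\{F: g^-\leq F\leq g^+\}$, and $\Nb(\eps,\mathcal H,L_p(\mu))$ is the least number of brackets with $\|g^+-g^-\|_{L_p(\mu)}\leq\eps$ that cover $\mathcal H$. Throughout, $d\geq2$, $U$ is the uniform law on $[0,1]^d$ and
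$$L=\log(1/\eps).$$
The positive constants $c,C,\eps_0$ depend only on $d$ unless otherwise stated, and $\asymp$ means equality up to such constants.

\cite{BGL} bounded the metric entropy of $\mathcal F_d$ in $L_2(U)$ by $C\eps^{-1}L^{d-1/2}$, and tied the converse inequality to the small ball problem for the Brownian sheet. That problem was solved by \cite{Talagrand} for $d=2$, and recently by \cite{BNU} for every $d$. For brackets, the best published bound we know is $C\eps^{-1}L^{2(d-1)}$, due to \cite{Gao}. When $d\geq3$ the exponent can be lowered to $d+\frac12$ by listing the points of the discrete approximations in \cite{ABN}. These rest on a colouring bound of \cite{Nikolov} which is now known to be sharp \citep{Wei,Wengiel}, so better colourings cannot help. Thus the exponent was located in $[\frac32,2]$ for $d=2$, and in $[d-\frac12,d+\frac12]$ for $d\geq3$.

We approach the question through trimmings. For $\alpha\in[0,1)$, the set of $\alpha$-trimmings of a probability $P$ is
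\begin{equation}\label{trim}
R_\alpha(P)=\big\{Q:\ Q\ll P,\ {\textstyle\frac{dQ}{dP}}\leq e^{\kappa}\big\},\qquad \kappa=\log\frac1{1-\alpha}
\end{equation}
(see \citealp{AE}). Equivalently, $Q\in R_\alpha(P)$ when $P$ is a contaminated version of $Q$ in the sense of \cite{Huber}. Following \cite{BIM}, we study the set of trimmings in the Kolmogorov metric. On the line that set is compact and tractable, and they use it to validate models approximately. Here we ask how large it is in $\R^d$, and we let the trimming level approach one. We will show that, for $\frac12\leq\alpha\leq1-\eps^d$,
\begin{equation}\label{main1}
\log N(\eps,R_\alpha(U))\ \asymp\ \log\Nb(\eps,R_\alpha(U),L_1(U))\ \asymp\ \eps^{-1}L^{d-1/2}\sqrt\kappa ,
\end{equation}
the upper bound being valid for any $P$ in place of $U$. For fixed $\alpha$ and $P=U$, the covering estimate is of the type known for functions with a bounded mixed derivative (see \citealp{DKLL,BNU}). The new features are the passage to brackets and, above all, the factor $\sqrt\kappa$.

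At the level $\alpha=1-\eps^d$, every copula is within $\eps$ of $R_\alpha(U)$. Denoting by $\mathcal C_d$ the class of copulas, (\ref{main1}) then leads to
\begin{equation}\label{main2}
\log N(\eps,\mathcal C_d)\ \asymp\ \log\Nb(\eps,\mathcal F_d,L_p(U))\ \asymp\ \eps^{-1}L^{d},\qquad 1\leq p<\infty,
\end{equation}
with constants depending also on $p$. Hence the bound of \cite{Gao} is sharp for $d=2$ and for no other dimension, and in $L_2$ the bracketing entropy always has larger order than the metric entropy.

Our second goal concerns data summaries. \cite{WeiYi} proved that $\eps^{-1}(L^2+\log n)$ is the order of the number of bits needed to count, up to $\eps n$, the points that an $n$-point subset of the $n\times n$ grid has in any rectangle. Their work essentially contains the case $d=2$ of the copula estimate in (\ref{main2}). To our knowledge no sharp bound was available for $d\geq3$, and we provide one.

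Several ingredients of the proofs are classical. The upper bound combines Maurey's sampling method \citep{Pisier} with the decomposition used in range trees \citep{Bentley}. As in \cite{Nikolov}, one coordinate is treated separately from the others. The lower bound tests d.f.'s against Haar functions \citep{Roth} and Riesz products \citep{Halasz,Temlyakov}, with auxiliary functions of the kind used by \cite{Talagrand}. Our products have random signs and are controlled by a second moment computation, as in multiplicative chaos \citep{Kahane}. This is close in spirit to the probabilistic small ball inequality of \cite{BNU}, although we do not use their results.

The paper is organized as follows. Section \ref{sec2} collects the facts on trimmings and copulas that we need. In Section \ref{sec3} we give an algorithm that summarizes a trimming, and deduce the upper bound in (\ref{main1}). Section \ref{sec4} presents the lower bound and derives (\ref{main2}). The relation with range counting is the subject of Section \ref{sec5}, and Section \ref{sec6} contains some final comments. The lower bound is proved in the Appendix.

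\section{Trimmings and Kolmogorov distance in $\R^d$}\label{sec2}

We keep the relation (\ref{trim}) between $\alpha$ and $\kappa$. Centres of covering balls may be arbitrary functions. They can be moved into the class at the price of doubling the radius.

If $Q\in R_\alpha(P)$, then $Q^{\otimes k}\leq e^{\kappa k}P^{\otimes k}$. In words, samples from trimmings of $P$ are trimmings of samples from $P$. This turns a randomized description of $Q$ into a covering, by a counting argument similar to the usual proof of the dual Sudakov inequality (see \citealp{LT}).

\begin{prop}\label{count}
Let $P$ be a probability on a finite set $G\subset\R^d$. Suppose that to every $\omega\in G^k$ we attach a set $\mathcal G(\omega)$ of at most $Z$ functions. Assume that, for every $Q\in R_\alpha(P)$, the set
$$\Omega_Q=\{\omega:\ d_K(F_Q,g)\leq\rho\mbox{ for some }g\in\mathcal G(\omega)\}$$
satisfies $Q^{\otimes k}(\Omega_Q)\geq\frac12$. Then $N(2\rho,R_\alpha(P))\leq 2Ze^{\kappa k}$.
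\end{prop}

\noindent\textbf{Proof.} Let $Q_1,\dots,Q_q\in R_\alpha(P)$ be at mutual distances greater than $2\rho$. No function is within $\rho$ of two of them, so each $\omega$ belongs to at most $Z$ of the sets $\Omega_{Q_i}$. Since $P^{\otimes k}(\Omega_{Q_i})\geq\frac12e^{-\kappa k}$, we get $q\leq2Ze^{\kappa k}$. A maximal family of this kind gives the covering. \hfill$\Box$

\medskip
Recall that a copula is a d.f. on $[0,1]^d$ with uniform marginals. A copula $H$ is nondecreasing in each variable and satisfies $|H(v)-H(v')|\leq\sum_i|v_i-v_i'|$. By Sklar's theorem, any d.f. $F$ on $\R^d$ with marginals $F_1,\dots,F_d$ can be written as
\begin{equation}\label{sklar}
F(z)=H(F_1(z_1),\dots,F_d(z_d))
\end{equation}
for some $H\in\mathcal C_d$ (see \citealp{Nelsen}). This allows us to reduce the study of trimmings to the grid $G_m=\{1,\dots,2^m\}^d$.

\begin{lemma}\label{grid}
Let $P$ be a probability on $\R^d$ and $2^m\geq2de^\kappa/\eps$. There is a probability $P^\sharp$ on $G_m$ such that $N(\eps,R_\alpha(P))\leq N(\eps/2,R_\alpha(P^\sharp))$.
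\end{lemma}

\noindent\textbf{Proof.} Write $F_P$ as in (\ref{sklar}) and let $P'$ be the law with d.f. $H$. Then $P$ is the image of $P'$ under the map $T=(F_1^{-1},\dots,F_d^{-1})$ formed by the marginal quantile functions. Given $Q\in R_\alpha(P)$, let $Q'$ have density $\frac{dQ}{dP}\circ T$ with respect to $P'$. We have $Q'\in R_\alpha(P')$ and $F_Q(z)=F_{Q'}(v)$, where $v_i=F_i(z_i)$.

Let $P^\sharp$ and $Q^\sharp$ be the images of $P'$ and $Q'$ under $v\mapsto v^\sharp$, where $v_i^\sharp=\max(1,\lceil2^mv_i\rceil)$. Then $Q^\sharp\in R_\alpha(P^\sharp)$. The marginal densities of $Q'$ are bounded by $e^\kappa$, so
$$|F_Q(z)-F_{Q^\sharp}(v^\sharp)|\leq de^\kappa2^{-m}\leq\eps/2 .$$
Since the map $z\mapsto v^\sharp$ does not depend on $Q$, the claim follows. \hfill$\Box$

\medskip
Copulas can be singular, but this is invisible at resolution $\eps$ if we allow heavy trimming.

\begin{ex}\label{checker}{\em Copulas are almost trimmings of the uniform law.}
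Take $H\in\mathcal C_d$ and $j=\lceil2d/\eps\rceil$. Divide $[0,1]^d$ into $j^d$ equal cubes, and spread uniformly over each cube the mass that $H$ gives to it. That mass is at most $1/j$, so the resulting d.f. $\tilde H$ has a density bounded by $j^{d-1}$. For $\eps\leq\eps_0$ this is at most $\eps^{-d}$, and so $\tilde H\in R_{1-\eps^d}(U)$. Both $H$ and $\tilde H$ are monotone, and they agree at the vertices of the cubes. Therefore $d_K(H,\tilde H)\leq d/j\leq\eps/2$, and
\begin{equation}\label{coptrim}
N(\eps,\mathcal C_d)\leq N(\eps/2,R_{1-\eps^d}(U)).
\end{equation}
\hfill$\Box$
\end{ex}

We close this section by relating copulas to brackets. We use the result on the line quoted in the Introduction: for $1\leq p<\infty$ and any probability $\mu$ on $\R$, the monotone functions from $\R$ to $[0,1]$ are covered by $e^{C_p/\eps}$ brackets of $L_p(\mu)$-size $\eps$, where $C_p$ depends only on $p$.

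\begin{prop}\label{brcop}
Let $\mathcal F(\R^d)$ be the class of all d.f.'s on $\R^d$. For any probability $\mu$ on $\R^d$ and $1\leq p<\infty$,
$$\log\Nb\big((d+4)\eps,\mathcal F(\R^d),L_p(\mu)\big)\leq\log N(\eps,\mathcal C_d)+dC_p/\eps .$$
\end{prop}

\noindent\textbf{Proof.} Fix $N(\eps,\mathcal C_d)$ copulas forming a $2\eps$-net of $\mathcal C_d$. For each marginal of $\mu$, fix a family of univariate brackets as above, with values in $[0,1]$. Given $F$ as in (\ref{sklar}), choose $H'$ in the net close to $H$, and brackets $g_i^-\leq F_i\leq g_i^+$. Then $F$ lies between the functions
$$H'\big(g_1^\pm(z_1),\dots,g_d^\pm(z_d)\big)\pm2\eps,$$
whose difference is at most $4\eps+\sum_i(g_i^+-g_i^-)(z_i)$. \hfill$\Box$

\section{Covering a set of trimmings}\label{sec3}

In this section $Q$ is a probability on $G_m$, $\log2\leq\kappa\leq m$ and $M=(m+1)^{d-1}$. We write points of $G_m$ as $z=(z',t)$, where $t$ is the last coordinate. A \emph{cell} is a product of $d-1$ dyadic subintervals of $\{1,\dots,2^m\}$. Every $z'$ belongs to exactly $M$ cells. Also, $\{x':x'\leq z'\}$ is the union of a family $\mathcal D(z')$ of at most $M$ disjoint cells, which we fix once and for all.

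We will describe $Q$ by means of two samples and a list of integers. The first sample cuts the cells into blocks, the second gives a rough estimate of $Q$, and the integers correct this estimate on the blocks. Given an integer $b\geq1$, set
$$s=\lceil bM/\kappa\rceil,\qquad\sigma=b^{-1}\sqrt{\kappa/M}.$$

\bigskip
\noindent\textbf{Algorithm for the construction of a summary of $Q$:}
\begin{itemize}
\item Draw independent $X_1,\dots,X_b,Y_1,\dots,Y_s$ with law $Q$. Let $Q_s$ be the empirical measure of the $Y_j$'s, and $\Delta=Q-Q_s$.
\item For each cell $I$, call \emph{cuts} of $I$ the last coordinates of those $X_j$ with $X_j'\in I$. Let $\tau_I(t)$ be the largest cut of $I$ not exceeding $t$, or $0$ if there is none.
\item For each cell $I$ and each cut $\tau$ of $I$, round $\Delta(I\times(0,\tau])/\sigma$ to one of the two adjacent integers, $a_{I,\tau}$. Do it independently and without bias. Set $a_{I,0}=0$.
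\item Output
\begin{equation}\label{decode}
\hat F(z)=F_{Q_s}(z)+\sigma\sum_{I\in\mathcal D(z')}a_{I,\tau_I(t)},\qquad z\in G_m .
\end{equation}
\end{itemize}

\begin{prop}\label{upgrid}
For every probability $P$ on $G_m$, every $\kappa\in[\log2,m]$ and every integer $b\geq1$,
$$N\big(C\sqrt{\kappa m}/b,\ R_\alpha(P)\big)\leq2e^{10bM}.$$
\end{prop}

\noindent\textbf{Proof.} We apply the algorithm to $Q\in R_\alpha(P)$. Put $S_z=\bigcup_{I\in\mathcal D(z')}I\times(\tau_I(t),t]$. The box $\{x\leq z\}$ is the disjoint union of $S_z$ and the sets $I\times(0,\tau_I(t)]$, so
\begin{equation}\label{split}
F_Q(z)-\hat F(z)=\Delta(S_z)+\sum_{I\in\mathcal D(z')}\big[\Delta(I\times(0,\tau_I(t)])-\sigma a_{I,\tau_I(t)}\big].
\end{equation}

First we show that $S_z$ has small mass. Fix $z$ and let $k_I=\lfloor bQ(I\times(\tau_I(t),t])\rfloor$. For an integer $k\geq0$, let $V_I(k)$ be the smallest set of the form $I\times(v,t]$ with $Q$-mass at least $k/b$, when there is one. The sets $V_I(k_I)$ are contained in $S_z$, which contains no $X_j$. For a nonrandom vector $(k_I)$, the probability that all the $X_j$ avoid the disjoint sets $V_I(k_I)$ is at most $\exp(-\sum_Ik_I)$. Adding over all vectors, we get
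$$\Pr\Big(\sum_Ik_I\geq h\Big)\leq e^{-h/2}\Big(\sum_{k\geq0}e^{-k/2}\Big)^M\leq e^{M-h/2}.$$
Take $h=2M+2dm+6$ and recall that $m\leq M$. Outside an event of probability $e^{-3}$, we have $Q(S_z)\leq(h+M)/b\leq CM/b$ for all the $2^{dm}$ points $z$.

Next we condition on the $X_j$'s, assuming that this bound holds, and put $x=dm+4$. By Bernstein's inequality, outside an event of probability $2e^{-4}$ we have, for all $z$,
$$|\Delta(S_z)|\leq\sqrt{\frac{2CMx}{bs}}+\frac xs\leq C\Big(\frac{\sqrt{\kappa m}}b+\frac{\kappa m}{bM}\Big)\leq C\frac{\sqrt{\kappa m}}b .$$
Given both samples, the sum in (\ref{split}) has at most $M$ independent centred terms, each ranging over an interval of length $\sigma$. By Hoeffding's inequality, outside an event of probability $2e^{-4}$ its absolute value is at most $\sigma\sqrt{Mx/2}\leq C\sqrt{\kappa m}/b$ for all $z$.

It remains to count the possible corrections. Let $\tau$ be a cut of $I$, let $\tau^-$ be the preceding cut (or $0$), and call $B=I\times(\tau^-,\tau]$ a block. Then
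$$|a_{I,\tau}-a_{I,\tau^-}|\leq2+|\Delta(B)|/\sigma .$$
There are at most $bM$ blocks, and their $Q$-masses add up to at most $M$. Given the $X_j$'s, the Cauchy--Schwarz inequality yields
$$\E\sum_B\frac{|\Delta(B)|}\sigma\leq\frac1\sigma\sum_B\sqrt{\frac{Q(B)}s}\leq\frac1\sigma\sqrt{\frac{bM^2}s}\leq bM .$$
Thus, outside an event of probability $\frac14$,
\begin{equation}\label{incr}
\sum_{I,\tau}|a_{I,\tau}-a_{I,\tau^-}|\leq6bM .
\end{equation}
The number of integer arrays satisfying (\ref{incr}) is at most $e^{6bM}(\sum_{k\in\mathbb Z}e^{-|k|})^{bM}\leq e^{7bM}$.

For $\omega=(X_1,\dots,Y_s)$, let $\mathcal G(\omega)$ consist of the functions (\ref{decode}) built from all these arrays. This set does not depend on $Q$. Since $e^{-3}+4e^{-4}+\frac14<\frac12$, Proposition \ref{count} applies with $k=b+s$, $Z=e^{7bM}$ and $\rho=C\sqrt{\kappa m}/b$. Finally, $\kappa(b+s)\leq3bM$. \hfill$\Box$

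\medskip
The general upper bound follows at once.

\begin{theorem}\label{upper}
Let $\eps\leq\eps_0$ and $\frac12\leq\alpha\leq1-\eps^d$. For every probability $P$ on $\R^d$,
$$\log N(\eps,R_\alpha(P))\leq C\eps^{-1}L^{d-1/2}\sqrt\kappa .$$
\end{theorem}

\noindent\textbf{Proof.} Take the least $m$ allowed in Lemma \ref{grid}. As $\kappa\leq dL$, we have $\kappa\leq m\leq CL$. Now apply Proposition \ref{upgrid} to $P^\sharp$, with $b=\lceil2C\sqrt{\kappa m}/\eps\rceil$. \hfill$\Box$

\medskip
The origin of the square root can be seen in the algorithm. Each sample point costs $\kappa$, so a fixed budget buys a number of points proportional to $1/\kappa$, and the sampling error grows like $\sqrt\kappa$.

\section{A lower bound with applications}\label{sec4}

We first state the converse of Theorem \ref{upper}, and then specialize both results to the highest trimming level.

\subsection{A lower bound for brackets}

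A $d_K$-ball of radius $\eps$ is a bracket of size $2\eps$ in every $L_p(U)$. The strongest form of the converse is therefore the one for brackets in $L_1(U)$.

\begin{theorem}\label{lower}
Let $\eps\leq\eps_0$ and $\frac12\leq\alpha\leq1-\eps^d$. Then
$$\log\Nb(\eps,R_\alpha(U),L_1(U))\geq c\,\eps^{-1}L^{d-1/2}\sqrt\kappa .$$
\end{theorem}

Together with Theorem \ref{upper}, this gives (\ref{main1}). In the proof, given in the Appendix, we trim the uniform law by keeping the points where a Gaussian field exceeds a high level. The resulting d.f.'s are told apart by a random test function whose absolute value has bounded expectation \emph{at every point}. For this reason a bracket gains nothing by being wide on a small set.

\subsection{Applications to copulas and distribution functions}

We can now answer the question raised in the Introduction.

\begin{theorem}\label{entropy}
Let $d\geq2$ and $\eps\leq\eps_0$.
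\begin{itemize}
\item[(a)] $\log N(\eps,\mathcal C_d)\asymp\eps^{-1}\log^d(1/\eps)$.
\item[(b)] For $1\leq p<\infty$, with constants depending only on $d$ and $p$,
$$\log\Nb(\eps,\mathcal F_d,L_p(U))\asymp\eps^{-1}\log^d(1/\eps).$$
The upper bound also holds for $\mathcal F(\R^d)$ in $L_p(\mu)$, uniformly over all probabilities $\mu$.
\end{itemize}
\end{theorem}

\noindent\textbf{Proof.} Take $\alpha=1-\eps^d$, so that $\kappa=dL$. The upper bound in (a) follows from (\ref{coptrim}) and Theorem \ref{upper}, and Proposition \ref{brcop} turns it into the upper bounds in (b). The lower bound in (b) follows from Theorem \ref{lower}, because $R_\alpha(U)\subset\mathcal F_d$ and the $L_p(U)$ norm dominates the $L_1(U)$ norm. Reading Proposition \ref{brcop} in the opposite direction, with $p=1$ and $\mu=U$, we get $\log N(\eps,\mathcal C_d)\geq c\eps^{-1}L^d-C\eps^{-1}$. This completes (a). \hfill$\Box$

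\begin{remark}
For an entropy of order $\eps^{-1}L^a$, the usual rate equation
$$\int_0^r\big(\eps^{-1}\log^a(1/\eps)\big)^{1/2}d\eps=\sqrt n\,r^2$$
has a solution of order $n^{-1/3}(\log n)^{a/3}$. With the bound of \cite{Gao} the exponent of $\log n$ is $2(d-1)/3$. Theorem \ref{entropy} reduces it to $d/3$, and shows that no further reduction can come from a better estimate of the bracketing numbers of $\mathcal F_d$.
\end{remark}

\section{Relations with the range counting setting}\label{sec5}

Consider data sets of $n$ points in $\{1,\dots,u\}^d$, with repetitions allowed. We want to replace each data set by a string of bits from which the number of points in any axis-parallel box can be recovered with error at most $\eps n$. Let $B(n,u,\eps)$ be the least length of strings for which this is possible. Only storage is measured, and no claim is made about computing time.

We use the following result of \cite{ABN}. For every probability $Q$ on $[0,1]^d$ and every $n\geq2$, there are $n$ points whose empirical d.f. is within $C(\log n)^{d-1/2}/n$ of $F_Q$ in Kolmogorov distance.

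\begin{theorem}\label{range}
If $\eps\leq\eps_0$, $u\geq1/\eps$ and $n\geq C\eps^{-1}L^{d-1/2}$, then
$$B(n,u,\eps)\asymp\eps^{-1}\big(\log^d(1/\eps)+\log u\big).$$
The upper bound holds for every $n$.
\end{theorem}

\noindent\textbf{Proof.} Write the empirical d.f. $F$ of the data as in (\ref{sklar}), and let $j=\lceil2^d(d+1)/\eps\rceil$. We store the index of a copula $H'$, from a fixed net, with $d_K(H,H')\leq1/j$. By Theorem \ref{entropy} this takes $C\eps^{-1}L^d$ bits. We also store the functions $\lfloor jF_i\rfloor/j$, each determined by $j$ elements of $\{1,\dots,u\}$. Substituting them into $H'$ we recover $F$ up to $(d+1)/j$. By inclusion and exclusion, we recover the frequency of any box up to $\eps$.

For the converse, Theorem \ref{entropy} provides $\exp(c\eps^{-1}L^d)$ copulas at mutual distances greater than $(d+5)\eps$. Since $u\geq1/\eps$, any two of them differ by more than $5\eps$ at a point of $\{1/u,\dots,1\}^d$. Approximate each copula within $\eps$ by the empirical d.f. of $n$ points, and round the points upwards to that grid. The rounding does not change the empirical d.f. on the grid. For any two of the resulting data sets, the counts in some box differ by more than $3\eps n$, so their strings are different. Hence $B\geq c\eps^{-1}L^d$.

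This finishes the proof unless $u\geq\eps^{-2}$. In that case let $k=\lfloor1/(4\eps)\rfloor$. Choose $k$ of the points $(x,1,\dots,1)$, $2\leq x\leq u$, and put $\lfloor n/k\rfloor\geq3\eps n$ observations on each. Put the remaining observations on $(1,\dots,1)$. Different choices need different strings, and there are $\binom{u-1}k\geq u^{k/2}$ choices. Hence $B\geq c\eps^{-1}\log u$. \hfill$\Box$

\medskip
For $d=2$ and $u=n$ this is the order found by \cite{WeiYi}, whose result also covers somewhat smaller data sets. For $d\geq3$ our summary is shorter, by a factor $\sqrt L$ in the first term, than the one obtained by listing the points of the approximation of \cite{ABN} to the copula.

\section{Conclusions}\label{sec6}

The trimming level interpolates between laws with a bounded density and arbitrary copulas, and the entropy grows along this scale exactly like $\sqrt\kappa$. At the upper end this gives the bracketing entropy of multivariate d.f.'s, the metric entropy of copulas and the storage needed for approximate range counting, all with the logarithmic exponent $d$.

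Our bounds are sharp only up to constants, and we have not tracked their dependence on the dimension. We have not considered trimming levels below $\frac12$, nor the range counting problem for data sets smaller than those in Theorem \ref{range}.

\appendix
\section*{Appendix}
\setcounter{section}{1}
\setcounter{lemma}{0}

We prove here Theorem \ref{lower}. We write $\ip\cdot\cdot$ for the inner product of $L_2(U)$, $|R|$ for the volume of a box $R$, and $F_0$ for the d.f. of $U$.

A dyadic box in $[0,1)^d$ has \emph{shape} $r=(r_1,\dots,r_d)$ if its sides have lengths $2^{-r_i}$. Let $\mathcal R_k$ be the family of dyadic boxes of volume $2^{-k}$. They come in $M_k=\binom{k+d-1}{d-1}$ shapes, and the boxes of each shape partition the cube. Fix an integer $m$, let $\mathcal R_+=\bigcup_{k\geq m}\mathcal R_k$, and from now on write
$$M=M_m,\qquad J=2^mM=\#\mathcal R_m,\qquad V=2^{-m}M,\qquad\theta=\frac{m+1}{4M}\leq\frac14 .$$
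Since $M_{m+j}\leq(1+j)^{d-1}M$,
\begin{equation}\label{sumV}
\sum_{k\geq m}\sum_{R\in\mathcal R_k}|R|^22^{(k-m)/2}=2^{-m}\sum_{j\geq0}M_{m+j}2^{-j/2}\leq CV .
\end{equation}

We use three functions on $[0,1)$. The Haar function $h$ takes the values $-1,1$ on the two halves. The function $w$ takes the values $-1,1,1,-1$ on the four quarters. Finally, $\Lambda(x)=\min(x,1-x)$. For a dyadic interval $I$, we transport them to $I$ by the increasing affine map, without normalization, and extend them by zero. This defines $h_I,w_I,\Lambda_I$, and $h_R,w_R,\Lambda_R$ denote the tensor products over the sides of $R$.

As $\int_x^1h_I=|I|\Lambda_I(x)$, a d.f. $F$ with density $p$ satisfies
\begin{equation}\label{roth}
\ip{F-F_0}{h_R}=|R|\,\ip{p-1}{\Lambda_R}.
\end{equation}
Moreover, for $R,R'\in\mathcal R_m$,
\begin{equation}\label{biorth}
\ip{w_{R'}}{\Lambda_R}=8^{-d}2^{-m}\ \mbox{ if }R=R',\qquad\ip{w_{R'}}{\Lambda_R}=0\ \mbox{ otherwise.}
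\end{equation}
The first identity follows from $\int w\Lambda=\frac18$. Different boxes of the same shape are disjoint. If the shapes differ, some side $I'$ of $R'$ is shorter than the corresponding side $I$ of $R$. Then $\Lambda_I$ is affine on $I'$, while $w_{I'}$ is orthogonal to affine functions.

Let $D(x,y)$ be the number of boxes of $\mathcal R_m$ containing both $x$ and $y$. All our second moment estimates come from the next lemma, in which the assumption $d\geq2$ is essential.

\begin{lemma}\label{second}
Let $\chi$ be a random function on $[0,1)^d$ such that
$$|\E\chi(x)\chi(y)|\leq b\,D(x,y)^2e^{\theta D(x,y)} .$$
If $k\geq0$, $R\in\mathcal R_k$, and $\phi$ vanishes outside $R$ and satisfies $|\phi|\leq1$, then
$$\E\ip\chi\phi^2\leq Cb\,|R|^22^{(k-m)/2}.$$
\end{lemma}

\noindent\textbf{Proof.} Let $x,y$ be independent and uniform on $R$, which has shape $r$. It suffices to bound the mean of $D^2e^{\theta D}$ by $C2^{(k-m)/2}$. Let $n_i$ be the number of initial binary digits shared by $x_i$ and $y_i$. The variables $n_i-r_i$ are independent, and take the value $l\geq0$ with probability $2^{-l-1}$. Hence $j=\sum_in_i-m$ satisfies $\E2^{j/2}\leq C2^{(k-m)/2}$.

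Now $D$ is the number of shapes $r'$ with $\sum_ir_i'=m$ and $r_i'\leq n_i$ for all $i$. Thus $D=0$ if $j<0$. If $j\geq0$, considering the differences $n_i-r_i'$ we see that $D\leq\min(M_j,M)$. For $j\leq m$,
$$\frac{M_j}M=\prod_{i=1}^{d-1}\frac{j+i}{m+i}\leq\frac{j+1}{m+1},$$
and so $\theta D\leq(j+1)/4$ for every $j\geq0$. Since $e^{1/4}<\sqrt2$, we get $D^2e^{\theta D}\leq M_j^2e^{(j+1)/4}\leq C2^{j/2}$. \hfill$\Box$

\medskip
Next we construct the random trimmings. We index the coordinates of $\R^J$ by $\mathcal R_m$, and denote by $\gamma$ the standard Gaussian measure on this space.

\begin{lemma}\label{family}
Let $\kappa_0\geq\log2$, and assume that $\delta=\sqrt{2\kappa_0/M}$ satisfies $\delta^2\leq\theta$. There are a number $\delta_*\geq c\delta$, a Borel set $A_0\subset\R^J$ with $\gamma(A_0)\geq\frac12$, and probability densities $p_\xi\leq e^{\kappa_0}$, $\xi\in A_0$, such that the numbers $a_R(\xi)=4\ip{p_\xi-1}{\Lambda_R}$ satisfy
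\begin{equation}\label{abounds}
\sum_{R\in\mathcal R_+}a_R(\xi)^2\leq C\delta^2V,\qquad\sum_{R\in\mathcal R_m}\big(a_R(\xi)-\delta_*2^{-m}\xi_R\big)^2\leq C\delta^4V .
\end{equation}
The map $\xi\mapsto p_\xi$ is measurable and takes finitely many values.
\end{lemma}

\noindent\textbf{Proof.} Let $\xi$ have law $\gamma$, and put $X=M^{-1/2}\sum_{R\in\mathcal R_m}\xi_Rw_R$. Each $X(x)$ is standard normal, and the correlation $\rho$ of $X(x)$ and $X(y)$ satisfies $|\rho|\leq D(x,y)/M$. With $\Phi$ the standard normal d.f., define $\beta\geq0$ by $1-\Phi(\beta)=e^{-\kappa_0}$, and set
$$\varphi=e^{\kappa_0}1_{(\beta,\infty)},\qquad f_\xi=\varphi(X),\qquad Z_\xi=\int f_\xi\,dU,\qquad p_\xi=1+\frac{f_\xi-Z_\xi}4 .$$
As $\E Z_\xi=1$, we have $Z_\xi\leq4$ with probability at least $\frac34$. On this event $p_\xi$ is a probability density, bounded by $1+e^{\kappa_0}/4\leq e^{\kappa_0}$. The last assertion of the lemma holds because $X$ is constant on the dyadic cubes of side $2^{-m-2}$.

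Let $A_j$ be the coefficients of $\varphi$ in the orthonormal basis of Hermite polynomials, and write $\varphi(x)=1+A_1x+\psi(x)$. Here $A_1$ is the mean of a standard normal variable conditioned to exceed $\beta$, so $A_1\geq\max(\beta,\sqrt{2/\pi})$. Since $\kappa_0\leq C(1+\beta^2)$, it follows that $A_1\geq c\sqrt{\kappa_0}$.

The hypercontractive inequality of \cite{Nelson} states that $\sum_jA_j^2v^j\leq\|\varphi\|_{1+v}^2$ for $0\leq v\leq1$, the norm being taken with respect to the standard normal law. In our case this gives
$$\sum_{j\geq0}A_j^2v^j\leq\exp\Big(\frac{2\kappa_0v}{1+v}\Big)\leq e^{2\kappa_0v}.$$
With $v=1/(2\kappa_0)$ we obtain $A_1^2\leq2e\kappa_0$. With $v=\max(|\rho|,1/(2\kappa_0))$ we obtain
$$|\E\psi(X(x))\psi(X(y))|=\Big|\sum_{j\geq2}A_j^2\rho^j\Big|\leq\frac{\rho^2}{v^2}e^{2\kappa_0v}\leq e\,\delta^4D^2e^{\theta D}.$$
Thus Lemma \ref{second} applies to $\psi(X)$ with $b=e\delta^4$, and to $A_1X$ with $b=e\delta^2$. In particular, taking $k=0$, the variable $\bar\psi=\int\psi(X)\,dU$ satisfies $\E\bar\psi^2\leq C\delta^4$.

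Since $\int X\,dU=0$, we have
$$a_R(\xi)=A_1\ip X{\Lambda_R}+\ip{\psi(X)-\bar\psi}{\Lambda_R}.$$
For $R\in\mathcal R_k$, $k\geq m$, the second moments of these two terms are at most $C\delta^2$ and $C\delta^4$, respectively, times $|R|^22^{(k-m)/2}$. For $R\in\mathcal R_m$, (\ref{biorth}) shows that the first term equals $\delta_*2^{-m}\xi_R$, with $\delta_*=8^{-d}A_1M^{-1/2}\geq c\delta$. By (\ref{sumV}), both bounds in (\ref{abounds}) hold in expectation. Let $A_0$ be the set where $Z_\xi\leq4$ and neither sum exceeds eight times its expectation. Markov's inequality gives $\gamma(A_0)\geq\frac12$. \hfill$\Box$

\medskip
The test function is a Riesz product with random signs, from which we remove the low frequencies.

\begin{lemma}\label{test}
Let $t>0$ with $t^2\leq\theta$, and let $\eta=(\eta_R)_{R\in\mathcal R_m}$ be independent symmetric signs. There is a function of the form
$$\nu_\eta=t\sum_{R\in\mathcal R_m}\eta_Rh_R+\sum_{R\in\mathcal R_+}e_R(\eta)\frac{h_R}{|R|},$$
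with finitely many nonzero terms, such that $\E\sum_{R\in\mathcal R_+}e_R^2\leq Ct^4V$ and, for every $x$,
$$\E\nu_\eta(x)=0,\qquad\E|\nu_\eta(x)|\leq C .$$
\end{lemma}

\noindent\textbf{Proof.} For each of the $M$ shapes $r$ in $\mathcal R_m$, let $Y_r$ be the sum of $\eta_Rh_R$ over the boxes of that shape. Put
$$\Pi=\prod_r(1+tY_r)=1+t\sum_rY_r+\Xi .$$
The $Y_r$ are independent, centred and take the values $\pm1$. Hence $\Pi\geq0$, $\E\Pi(x)=1$ and $\E\Xi(x)=0$. Also, $\E Y_r(x)Y_r(y)$ equals $\pm1$ for $D=D(x,y)$ shapes, and vanishes for the rest. Expanding the product,
$$|\E\Xi(x)\Xi(y)|\leq(1+t^2)^D-1-t^2D\leq t^4D^2e^{\theta D}.$$
Define $e_R=\ip\Xi{h_R}$ for every dyadic box $R$. Only finitely many are nonzero, because $\Xi$ is constant on the dyadic cubes of side $2^{-m-1}$. By Lemma \ref{second},
\begin{equation}\label{ebound}
\E e_R^2\leq Ct^4|R|^22^{(k-m)/2},\qquad R\in\mathcal R_k,\ k\geq0 .
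\end{equation}
With (\ref{sumV}), this gives the bound on $\E\sum_{\mathcal R_+}e_R^2$. Clearly $\E\nu_\eta(x)=0$.

Let $E_i$ denote integration in the $i$-th variable. The orthogonal projection onto the span of all the $h_R$ is $\prod_i(\mathrm{Id}-E_i)$. Therefore
$$\nu_\eta=\prod_{i=1}^d(\mathrm{Id}-E_i)\Pi-W,\qquad W=\sum_{k<m}\sum_{R\in\mathcal R_k}e_R\frac{h_R}{|R|}.$$
The first term is a signed sum of $2^d$ nonnegative functions, each with expectation one at every point. It remains to bound $\E|W(x)|$.

If $d=2$, two different shapes in $\mathcal R_m$ differ in both coordinates. A product of two or more Haar functions with different such shapes is then either zero or $\pm h_S$, with $|S|<2^{-m}$. So $W=0$.

If $d\geq3$, consider the maps that add modulo $2$ a fixed string to the first $m+1$ binary digits of each coordinate. They act transitively on the dyadic cubes of side $2^{-m-1}$, and they permute, up to signs, the Haar functions of each shape. Hence they preserve the laws of $\Xi$ and $W$, and $\E W(x)^2$ does not depend on $x$. By (\ref{ebound}),
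$$\E W(x)^2=\sum_{k<m}\sum_{R\in\mathcal R_k}\frac{\E e_R^2}{|R|}\leq Ct^4\sum_{k<m}M_k2^{(k-m)/2}\leq C\theta^2M\leq C,$$
since $M\geq(m+1)^2/2$ in this case. \hfill$\Box$

\medskip
\noindent\textbf{Proof of Theorem \ref{lower}.} Let $c_1\in(0,1)$ be a small constant, to be fixed below, and set
$$t=c_1\sqrt\theta,\qquad\kappa_0=\min\big(\kappa,\ c_1^2(m+1)/8\big).$$
We take $m$ so large that $\kappa_0\geq\log2$ and $J\geq64$. Then $\delta\leq t\leq c_1$ and $t^2\leq\theta$, so Lemmas \ref{family} and \ref{test} apply, with constants that do not depend on $c_1$. For $\xi\in A_0$, the d.f. $F_\xi$ of $p_\xi$ belongs to $R_\alpha(U)$.

Consider a bracket with $0\leq g^-\leq g^+\leq1$ and $\int(g^+-g^-)\,dU\leq\eps$. Let
$$A=\{\xi\in A_0:\ g^-\leq F_\xi\leq g^+\},$$
and suppose that $\gamma(A)\geq e^{-J/100}$. We will deduce a lower bound for $\eps$ from two estimates of
$$S(\eta)=\sup_{\xi\in A}\ip{F_\xi-F_0}{\nu_\eta}.$$
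On the one hand, $S(\eta)\leq\ip{g^--F_0}{\nu_\eta}+\ip{g^+-g^-}{|\nu_\eta|}$. By Lemma \ref{test},
\begin{equation}\label{Sup}
\E S(\eta)\leq C\eps .
\end{equation}

On the other hand, we can realize $\eta$ as the vector of signs of a vector $\zeta$ with law $\gamma$. The Euclidean distance $\Theta=\mathrm{dist}(\zeta,A)$ is a $1$-Lipschitz function of $\zeta$. The Gaussian concentration inequality (Theorem 5.6 in \citealp{BLM}) gives
$$\gamma(A)\leq\Pr(\Theta=0)\leq e^{-(\E\Theta)^2/2},$$
so that $\E\Theta\leq\sqrt{J/50}$. Given $\zeta$, take $\xi\in A$ within distance $\Theta+1$ of it. Then
$$\sum_{R\in\mathcal R_m}\xi_R\eta_R\geq\sum_{R\in\mathcal R_m}|\zeta_R|-\sqrt J(\Theta+1).$$
The right-hand side has expectation at least $J(\sqrt{2/\pi}-\sqrt{1/50}-\frac18)\geq J/2$.

By (\ref{roth}), (\ref{abounds}), the Cauchy--Schwarz inequality and the identity $4^{-m}J=V$,
\begin{align*}
4S(\eta)&\geq t2^{-m}\sum_{R\in\mathcal R_m}a_R(\xi)\eta_R+\sum_{R\in\mathcal R_+}a_R(\xi)e_R\\
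&\geq t\delta_*4^{-m}\Big(\sum_{R\in\mathcal R_m}|\zeta_R|-\sqrt J(\Theta+1)\Big)-Ct\delta^2V-C\delta\sqrt V\Big(\sum_{R\in\mathcal R_+}e_R^2\Big)^{1/2}.
\end{align*}
The last expression no longer involves $\xi$. Taking expectations,
$$4\,\E S(\eta)\geq tV\big(\delta_*/2-C\delta^2-C\delta t\big).$$
Since $\delta_*\geq c\delta$ and $\delta,t\leq c_1$, we can fix $c_1$, depending only on $d$, so that the right-hand side is at least $c\,t\delta V$. Now $t\delta V=c_12^{-m}\sqrt{\kappa_0(m+1)/2}$. Comparing with (\ref{Sup}), we find a constant $c_2>0$ such that
\begin{equation}\label{need}
\eps\geq c_2\,2^{-m}\sqrt{\kappa_0m}.
\end{equation}

To conclude, let $m$ be the largest integer with $2^m\leq c_3\sqrt{\kappa L}/\eps$, where $c_3$ is another small constant. Recall that $\log2\leq\kappa\leq dL$. For $\eps\leq\eps_0$ we then have $L\leq m\leq2L$, and hence $\kappa_0\geq c_1^2\kappa/(8d)$. The choice $c_3=c_1c_2/(4\sqrt d)$ makes (\ref{need}) false. Therefore every bracket of size $\eps$ corresponds to a set $A$ with $\gamma(A)<e^{-J/100}$. As $\gamma(A_0)\geq\frac12$, at least $\frac12e^{J/100}$ brackets are needed to cover $R_\alpha(U)$, and
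$$J\geq c\,2^mm^{d-1}\geq c\,\eps^{-1}L^{d-1/2}\sqrt\kappa .$$
\hfill$\Box$

\end{document}
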